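\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\el}{endol}
\newcommand{\K}{\mathcal K}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\C}{\mathcal C}
\newcommand{\Z}{\mathbb Z}

\title{\bf\Large Infinite families of indecomposables\\ for Artin algebras of infinite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that every Artin algebra of infinite representation type has, for infinitely many $d$, infinitely many non-isomorphic indecomposable modules of endolength $d$. Bautista, P\'erez and Salmer\'on obtained this for algebras over perfect fields and asked whether it holds more generally. If the base ring has infinite residue field, the families can be chosen of constant length. This proves the second Brauer--Thrall conjecture over every infinite field. It also follows that every representation-infinite Artin algebra has a generic module.
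\end{abstract}

\section{Introduction}

Throughout, \emph{$R$ is a commutative artinian local ring with residue field $k_0$, and $\Lambda$ is an Artin $R$-algebra}. The field $k_0$ is arbitrary, and $R$ need not contain a field. Every Artin algebra is a finite product of algebras of this kind. Unless stated otherwise, modules are finitely generated left modules. The \emph{length} $\ell(M)$ of a module is its length over $R$, and its \emph{endolength} $\el(M)$ is its length over $\End(M)$.

\begin{definition}
The algebra $\Lambda$ is \emph{discrete} if it has finitely many isomorphism classes of modules of each length. Following \cite{BPS}, it \emph{satisfies EBTII} if, for infinitely many $d$, it has infinitely many isomorphism classes of indecomposable modules of endolength $d$.
\end{definition}

For a representation-infinite algebra over a perfect field, Bautista, P\'erez and Salmer\'on \cite{BPS} construct a representation embedding from the modules over a bounded principal ideal domain, and deduce EBTII. They ask whether EBTII holds for other Artin algebras, and point out that this is open already over imperfect fields. Their construction starts from one infinite family of constant endolength. In general, even this first family was not known to exist. We obtain it from the following result.

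\begin{theorem}\label{T:closed}
If $k_0$ is separably closed and $\Lambda$ is discrete, then $\Lambda$ has finite representation type.
\end{theorem}

Descent to an arbitrary residue field then answers the question completely.

\begin{theorem}\label{T:main}
Every Artin algebra $\Lambda$ of infinite representation type satisfies EBTII. If $k_0$ is infinite, each of the infinite families can be chosen of constant length. In particular, the second Brauer--Thrall conjecture holds for finite-dimensional algebras over every infinite field.
\end{theorem}

By \cite[9.6]{CB}, an Artin algebra with infinitely many indecomposables of one endolength has a \emph{generic} module, that is, an indecomposable module of infinite length and finite endolength. So we get:

\begin{corollary}
Every representation-infinite Artin algebra has a generic module.
\end{corollary}

\begin{remark}
The embedding of \cite{BPS} itself does not exist for all Artin algebras. Take $R=\Z/p^2$ and $\Lambda=\Z[x]/(p^2,px,x^2)$. This local ring has a two-dimensional radical of square zero, so it is representation-infinite. If an $R$-algebra $\Gamma$ is a domain, then $p\Gamma=0$. Hence any additive functor from $\Gamma$-modules to $\Lambda$-modules takes its values in the modules over $\mathbb F_p[x]/(x^2)$, which has only two indecomposables. We do not decide whether the embedding exists over all imperfect fields.
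\end{remark}

Over algebraically closed fields, the second Brauer--Thrall conjecture was proved by Bautista \cite{Ba} and Bongartz \cite{Bo1}, using the multiplicative basis theorem \cite{BGRS}. The case of infinite perfect fields follows, and the general case is recorded as open in \cite{Sch}. Representation embeddings over algebraically closed fields are constructed in \cite{Bo2} and \cite{En}. The closest result I know for arbitrary Artin algebras is that of Chen, Chen, Wen and Xia \cite{CCWX}: if the indecomposables are determined by their composition factors, then the type is finite. For infinite $k_0$ this is a consequence of (\ref{T:main}). Our proof uses none of these results, so it also gives a new proof in the algebraically closed case.

Several of its ingredients have a long history. The plan of attacking the conjecture through vector space categories is due to Nazarova and Roiter \cite{NR}; see \cite{Ri1}, and \cite{Bo2} for the gaps in their argument. The normal form of \S\ref{S:normal} is modelled on the one that Roiter and Sergeichuk \cite{RS} give for problems of finite type over algebraically closed fields; our ties correspond to the edges of dyadic sets in \cite{NR2}. We use coverings and gradings in the spirit of \cite{Ga} and \cite{GG}, cleaving as in \cite{BGRS}, and the separation argument of \cite{BLS} and \cite{DP}. The last section adapts Smal\o's inductive step \cite{Sm} to endolength, using additive functions as in \cite{HPR}.

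\section{Strategy for the proof of theorem (\ref{T:closed})}

Until the end of \S\ref{S:reduction}, $k$ is a separably closed field of characteristic exponent $p$. Every finite-dimensional division $k$-algebra is then a purely inseparable field extension, which we identify with a subfield of $\bar k$. For two such fields $F,F'$, the only simple $F$-$F'$-bimodule is the compositum $FF'$. We fix a finite extension $K$ of $k$ and write $\dim U=\dim_kU/[K:k]$.

\begin{definition}
A \emph{space problem} consists of a Hom-finite Krull--Schmidt $k$-category $\K$ with finitely many indecomposables, a finite set of \emph{peaks}, and for each peak $g$ a $k$-linear functor $M_g$ from $\K$ to finite-dimensional $K$-spaces. Its \emph{objects} are fixed representatives $X$ of the indecomposables of $\K$. We put $K_X=\End X/\rad\End X$.

A \emph{representation} $N=(V,Z,f)$ consists of finite-dimensional $K$-spaces $V_g$, some $Z\in\K$, and $K$-linear maps $f_g:V_g\to M_gZ$. Morphisms are pairs of maps $V\to V'$, $Z\to Z'$ compatible with the $f_g$. We write $\widehat X=(0,X,0)$. The \emph{dimension vector} $d$ of $N$ lists the numbers $d_g=\dim V_g$ and the multiplicities $d_X$ of the objects in $Z$. The problem is \emph{discrete} if there are finitely many isomorphism classes for each $d$.
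\end{definition}

The representations form an exact Krull--Schmidt category, whose conflations are the sequences that split in $V$ and in $Z$. With $\Hom_K$ taken peak by peak, there is an exact sequence
\begin{multline*}
0\to\Hom(N,N')\to\Hom_K(V,V')\oplus\K(Z,Z')\\
\to\Hom_K(V,MZ')\to\Ext(N,N')\to0.
\end{multline*}
So the \emph{Tits form}
$$q(d)=\dim\End_K(V)+\dim\K(Z,Z)-\dim\Hom_K(V,MZ)$$
equals $\dim\End N-\dim\Ext(N,N)$. This category is dual to a category of prinjective modules. By \cite{PS}, see also \cite{DRSS}, every indecomposable has a source map and a sink map, and every non-projective one is the end term of an almost split conflation.

A \emph{path} is a sequence of nonzero non-isomorphisms between indecomposables. This defines predecessors and cycles. If $N,N'$ are indecomposable and $\Ext(N,N')\ne0$, the middle term of a non-split conflation gives a path from $N'$ to $N$.

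\begin{lemma}\label{L:tits}
For a discrete problem there is $c>0$ such that $q(d)\ge c\|d\|^2$ for all real vectors $d\ge0$.
\end{lemma}

\begin{proof}
Let $d\neq0$ be integral. The algebraic $k$-group of units of $\End_K(V)\times\K(Z,Z)$ acts on the affine space $\Hom_K(V,MZ)$, and the scalars act trivially. The $k$-points of this space are dense and form finitely many orbits, so one orbit is dense. Hence $q(d)>0$. Finally, a rational quadratic form attains its minimum on the standard simplex at a rational point.
\end{proof}

\begin{remark}\label{R:spaces}
Suppose there is one peak. An \emph{$M$-space} is a pair $(V,L)$, where $L$ is a subfunctor of $\Hom_K(V,M-)$. By Yoneda's lemma, $f$ is a morphism $\K(Z,-)\to\Hom_K(V,M-)$. It is a projective cover of its image $L$ exactly when $N$ has no summand $\widehat X$. Thus the representations without such summands correspond bijectively, up to isomorphism, to the $M$-spaces, and the bijection respects direct sums. The problem is discrete if and only if there are finitely many classes of $M$-spaces for each $V$.

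Consequently, discreteness and finiteness of type depend only on the image of $\K$ under $M$, so we may take $M$ faithful. Discreteness passes to subquotients of $M$. It clearly passes to subsets of the objects. It also passes to \emph{enlargements}, by which we mean that more $K$-linear maps are allowed as morphisms, while the objects remain indecomposable and non-isomorphic.
\end{remark}

The core of the paper is the following statement.

\begin{theorem}\label{T:space}
A discrete space problem with one peak has only finitely many indecomposable representations up to isomorphism.
\end{theorem}

We bring the problem to a normal form and lift every indecomposable to a simply connected cover. Each such cover has finite type, and its Tits form bounds its size. Theorem (\ref{T:closed}) then follows by induction on the length of $\Lambda$.

\section{Covers}

Fix a discrete problem $\V=(\K,M)$ with one peak and $M$ faithful. For each object $X$, choose a composition series of $MX$ over $K\otimes_k\End X$ and a $K$-linear splitting $MX=\bigoplus_xM_x$ of this series. The indices $x$ are the \emph{points} of $X$, and $r_X$ is their number. Each $M_x$ is isomorphic to $KK_X$. A morphism $h:X\to Y$ is a matrix, with an entry $h(x,y):M_x\to M_y$ at each \emph{position} $(x,y)$. Endomorphisms are triangular, and all their diagonal entries equal their class in $K_X$.

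\begin{definition}
A \emph{cover} of $\V$ consists of a finite set of peaks and finitely many copies of objects of $\V$. Each point of each copy is placed at one of the peaks, subject to two conditions.
\begin{enumerate}
\item[(C1)] Distinct points at the same peak are copies of distinct points of $\V$.
\item[(C2)] Given copies of $X$ and $Y$ and $h\in\K(X,Y)$, let $\pi h$ be obtained by erasing the entries between points at different peaks. Then $\pi h\in\K(X,Y)$.
\end{enumerate}
A cover is a space problem. Its objects are the copies, its morphisms are the $h$ with $\pi h=h$, and $M_gX$ is the sum of the $M_x$ with $x$ at $g$. By (C1), distinct copies are not isomorphic. We often denote a copy by the same letter as its original.
\end{definition}

Forgetting the peaks gives the \emph{push-forward} functor $F$ from representations of a cover to those of $\V$.

\begin{lemma}\label{L:cleave}
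Every cover is discrete.
\end{lemma}

\begin{proof}
Applying $\pi$ to both components of a morphism gives a retraction $\Hom(FN,FN')\to\Hom(N,N')$, natural in $N$ and $N'$. Let $N_1,\dots,N_m$ be non-isomorphic indecomposables with nonzero $Z$-components and $FN_i\cong L$. Let $Y$ be the sum of all objects of the cover, and put $T=\widehat Y\oplus\bigoplus_iN_i$.

The $\End T$-modules $\Hom(T,N_i)$ are non-isomorphic indecomposable summands of $\Hom(FT,L)$. By Krull--Schmidt, their direct sum is a summand too. Since $\Hom(\widehat Y,N_i)\ne0$, we get $m\le\dim_k\Hom(F\widehat Y,L)$. As $\V$ is discrete, the cover has finitely many indecomposables of each dimension vector.
\end{proof}

\section{A normal form}\label{S:normal}

Put $\omega_X=[KK_X:K][KK_X:K_X]$. Consider a cover in which each endomorphism ring is $K_X$, there are no morphisms between distinct objects, and each peak carries at most two points, from distinct objects. Given numbers $m_X>0$, let $d_X=m_X/\dim M_x$, and let $d_g$ be half the sum of the $m_X$ over the points at $g$. Then (\ref{L:tits}) and (\ref{L:cleave}) give
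\begin{equation}\tag{Q}\label{E:test}
0<4q(d)=\sum_X\Big(\frac4{\omega_X}-r_X\Big)m_X^2-2\sum m_Xm_Y,
\end{equation}
where the last sum has one term for each peak shared by two objects $X,Y$.

Let $\Pi(X,X)$ be the sum of the diagonal $K_X$ and all strictly triangular matrices. It is a local algebra containing $\End X$.

\begin{lemma}\label{L:object}
We have $r_X\omega_X\le3$. Moreover, $\rad\End X$ maps each term of the composition series of $MX$ onto the next one.
\end{lemma}

\begin{proof}
Keep only the object $X$, enlarge $\End X$ to $\Pi(X,X)$, and place each point at its own peak. Then (\ref{E:test}) gives the inequality. In particular, $K_X=K$ if $r_X>1$. If the second assertion failed, $MX$ would have a two-dimensional subquotient on which $\End X$ acts through its residue field $K$. The corresponding problem is discrete by (\ref{R:spaces}), but has $q(1,1)=0$.
\end{proof}

We call $X$ \emph{single}, \emph{double} or \emph{triple} according as $r_X=1,2,3$, and \emph{big} if $r_X>1$. We call it \emph{split} if $K_X=K$. A non-split object is single; in that case $p\in\{2,3\}$, and one of $K,K_X$ has index $p$ in the other.

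Let $M^x$ be the term of the composition series with top $M_x$. By (\ref{L:object}), these terms are the only nonzero submodules of $MX$. Write $x\ge y$ if $M^y\subseteq\K(X,Y)M^x$. This is a partial order on the points, in which the points of each object form a chain. Write $x\parallel y$ for incomparable points. For $X\ne Y$, let $\Pi(X,Y)$ consist of all matrices supported on the positions $(x,y)$ with $x>y$. Then $\Pi$ is an enlargement of $\K$, and every placement satisfying (C1) is a cover of it.

\begin{lemma}\label{L:order}
None of the following occurs, where $x\ne x'$, $y\ne y'$ and $z\ne z'$ are points of big objects $X,Y,Z$.
\begin{enumerate}
\item[(a)] $x\parallel y$ and $x'\parallel y'$.
\item[(b)] $x\parallel y'$, $y\parallel z'$ and $z\parallel x'$.
\item[(c)] Two points of triples are incomparable.
\item[(d)] Each point of some triple is incomparable with some point.
\item[(e)] Two points of one triple are each incomparable with a point of a big object.
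\end{enumerate}
\end{lemma}

\begin{proof}
Form a cover of $\Pi$ with a new copy for each mention of an object. Place each incomparable couple at its own peak, and every remaining point at its own peak. The coefficient $4/\omega_X-r_X$ is at most $3$ in general, at most $2$ for big objects, and $1$ for triples. Take $m=3$ on the given triple in (d), $m=2$ on the given triple in (e), and $m=1$ on all other copies. In each case (\ref{E:test}) fails.
\end{proof}

For single and double objects, $\End X=\Pi(X,X)$. Let $X$ be a triple with points $x_3>x_2>x_1$, and let $J=\rad\End X$. By (\ref{L:object}), $J^2$ is the line at $(x_3,x_1)$, and $J/J^2$ is a $K$-subspace of $K^2$ lying on neither axis. So either $\End X=\Pi(X,X)$ or, in suitable bases of the $M_x$, the algebra $\End X$ is cut out of $\Pi(X,X)$ by
$$h(x_2,x_1)-h(x_3,x_2)=\delta(h_0).$$
Here $h_0\in K$ is the diagonal entry and $\delta:K\to K$ is a $k$-linear map. In the second case we call $X$ \emph{self-tied}.

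A position is \emph{free} if every matrix supported on it is a morphism. For $X\ne Y$, a position $(x,y)$ with $x>y$ is a \emph{corner} if no point of $X$ below $x$ is above $y$, and no point of $Y$ above $y$ is below $x$. Two corners $(x,y)$, $(x',y')$ satisfy either $x>x'$ and $y>y'$, or the opposite inequalities. Each corner entry is nonzero for some morphism.

\begin{lemma}\label{L:hom}
Let $X\ne Y$, and suppose that at least one of them is split. Then $\K(X,Y)$ either equals $\Pi(X,Y)$ or is cut out of it by one $K$-linear relation among two or three corner entries.
\end{lemma}

\begin{proof}
Suppose there is just one corner. By (\ref{L:object}), the radical of the bimodule $\Pi(X,Y)$ consists of the matrices vanishing at that corner, and the quotient is simple. Nakayama's lemma gives $\K(X,Y)=\Pi(X,Y)$. So we may assume that $X$ and $Y$ are big. The vectors of corner entries of morphisms form a $K$-space $H$.

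\smallskip\noindent\emph{Claim: if there are three corners, then $\dim H\ge2$.}
Otherwise keep only $X$ and $Y$. Enlarge the category to $\Pi$, except that matrices $X\to Y$ must still have their corner vector in $H$. Place the two points of each corner at a common peak, using three peaks. In this cover $q(1,\dots,1)=3+3-6=0$, a contradiction.

\smallskip
It remains to prove that the non-corner positions $(x,y)$ with $x>y$ are free.

Suppose first that $Y$ is not self-tied. For a point $y$ of $Y$, let $c(y)$ be the number of points of $X$ above $y$. Let $y^+$ be the next point of $Y$ above $y$, with $c(y^+)=0$ if there is none. Let $D_c$ be the space of linear forms on $MX$ supported on the $c$ highest points, with $D_{-1}=0$. These spaces are the only $\End X$-submodules of the dual of $MX$, and the components $h_y$ of the morphisms $h$ fill $D_{c(y)}$.

The forms $\varphi$ for which $\varphi\otimes y$ is a morphism make up a submodule $\Phi_y$. Composing with the matrix units of $Y$ shows that $\Phi_y\supseteq D_{c(y^+)}$. For $n\in\rad\End X$ we have $(hn)_y\in D_{c(y)-1}$. This lies in $\Phi_y$ unless $c(y)\ge c(y^+)+2$, which happens for at most one $y$ because $c\le3$. Subtracting the other components from $hn$, we see that $(hn)_y\in\Phi_y$ for that $y$ as well. Thus $\Phi_y\supseteq D_{c(y)-1}+D_{c(y^+)}$ for all $y$, as required. The case where $X$ is not self-tied is dual.

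Suppose finally that both are self-tied. By (\ref{L:order})(c), their six points form a chain. If a point of $Y$ lies in one of the two gaps of $X$, some composite $X\to Y\to X$ has a nonzero entry across that gap. It then has a nonzero entry across the other gap, which therefore also contains a point of $Y$. The same holds with $X$ and $Y$ exchanged. So either one object lies entirely above the other, and there is at most one corner, or the points alternate.

In the alternating case we may assume $x_3>y_3>x_2>y_2>x_1>y_1$. Choose $h':Y\to X$ with nonzero entries at $(y_3,x_2)$ and $(y_2,x_1)$. For any $h:X\to Y$, the self-tie conditions on $h'h$ and $hh'$ show that the three entries $h(x_i,y_i)$ vanish simultaneously. This contradicts the Claim.
\end{proof}

The maps $\delta$ may be nonzero when $K\ne k$. The next lemma removes them.

\begin{lemma}\label{L:untwist}
Let $X$ be self-tied, and let $\K_0$ be obtained from $\K$ by replacing its $\delta$ by $0$. Then $\K_0$ is a category, and the two problems have the same number of isomorphism classes in each dimension vector.
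\end{lemma}

\begin{proof}
The two endomorphism rings have the same radical, and their elements differ by strictly triangular matrices. So $\K_0$ is a category by (\ref{L:hom}).

Let $A$ be the set of points $a$ such that $(x_3,a)$ is free. It is closed downwards, contains all points below $x_2$, and does not contain $x_2$. We check that $(b,x_1)$ is free for every $b\notin A\cup\{x_2\}$. This is clear if $b>x_2$. Otherwise $b\parallel x_2$, and $b$ does not belong to a triple, by (\ref{L:order})(c).
\begin{itemize}
\item If $b$ belongs to a single object, then $x_3>b$ or $b>x_1$ by (\ref{L:order})(d). The corresponding position is free, so the second case holds.
\item If $b$ belongs to a double, then $x_3>b>x_1$ by (\ref{L:order})(e). The position $(x_3,b)$ occurs in a relation, so $b$ is the upper point of its double. Then $(b,x_1)$ occurs in no relation.
\end{itemize}

It suffices to compare the orbits of subspaces $V\subseteq MZ$. Let $U=K^n$, where $n$ is the multiplicity of $X$ in $Z$, and write $x_iU$ for the component of $MZ$ at $x_i$. Let $M_A$ be the sum of the components at points of $A$, and put
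$$U'(V)=\{u\in U\mid x_2u\in V+M_A\}.$$
An automorphism $h$ of $Z$, in either category, has a diagonal block $h_0\in GL(U)$, and $h_0U'(V)=U'(hV)$. Every $h_0$ occurs. So every orbit contains a subspace $V$ for which $U'(V)$ is spanned by an initial set of standard basis vectors.

Let $V,V_1$ be two such subspaces, with $hV=V_1$ in one of the categories. Then $U'=U'(V)=U'(V_1)$ is preserved by $h_0$. It is therefore preserved by the matrix $\delta(h_0)$, obtained by applying $\delta$ to each entry. Write $\delta(h_0)=\eta_1-\eta_2$ with $\eta_1U'=0$ and $\eta_2U\subseteq U'$. We can then choose two linear maps:
\begin{itemize}
\item $\phi_1:MZ\to x_1U$, which kills $V+M_A$ and sends $x_2u$ to $x_1\eta_1u$;
\item $\phi_2$, which kills all components except $x_3U$ and sends $x_3u$ into $V_1\cap(x_2\eta_2u+M_A)$.
\end{itemize}
Their sum $\phi$ maps $V$ into $V_1$. Apart from the blocks $\eta_1$ at $(x_2,x_1)$ and $\eta_2$ at $(x_3,x_2)$, it is supported on free positions. Hence one of $h\pm\phi$ is a morphism of the other category. It has the same diagonal blocks as $h$, so it is invertible, and it maps $V$ onto $V_1$.
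\end{proof}

By Krull--Schmidt, the two problems also have the same number of indecomposables in each dimension vector. \emph{From now on we assume that all the maps $\delta$ are zero.}

\begin{definition}
The \emph{tie} from $X$ to $Y\ne X$ is the set of corners occurring in the relation of (\ref{L:hom}), if there is one. For self-tied $X$, the set $\{(x_3,x_2),(x_2,x_1)\}$ is the tie from $X$ to $X$. So there is at most one tie from one object to another. A \emph{link} is a couple $(x,x')$ of points of one object with $x>x'$. We draw an \emph{arrow} $(x,x')\to(y,y')$ if $\{(x,y),(x',y')\}$ is a tie.
\end{definition}

\begin{lemma}\label{L:ties}
The following statements, and their duals for incoming ties, hold.
\begin{enumerate}
\item[(a)] If $l\to l_1$ and $l\to l_2$ with $l_1\ne l_2$, then $l_1\to l_2$ or $l_2\to l_1$.
\item[(b)] At most two links of a triple are sources of arrows.
\item[(c)] Suppose there is a three-term tie from $X$ to $Y$. Then every other tie starting at $X$ is an arrow $l\to l'$. Moreover $l'\to l_Y$, where $l_Y$ is the link of $Y$ matched with $l$ by the three-term tie.
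\end{enumerate}
\end{lemma}

\begin{proof}
We first prove the following assertion.

\smallskip\noindent$(*)$ \emph{Let $\{(x_i,y_i)\}$ be a tie from $X$ to $Y$, and suppose $x_i>z>y_i$ for some $i$ and some point $z$ of $Z$. Then there are $j\ne i$ and a point $z'$ of $Z$ such that $\{(x_i,z),(x_j,z')\}$ and $\{(z,y_i),(z',y_j)\}$ are ties.}

\smallskip
We have $Z\ne X,Y$. Let $\Sigma$ be the set of indices $j$ for which some point $z_j$ of $Z$ satisfies $x_j>z_j>y_j$. If $(x_j,z_j)$ or $(z_j,y_j)$ were free, some composite $X\to Z\to Y$ would have exactly one nonzero entry on the tie. So both positions belong to ties, and $z_j$ is unique.

The relation for composites now reads
$$\sum_{j\in\Sigma}c_j\,h'(x_j,z_j)\,h''(z_j,y_j)=0\qquad(h':X\to Z,\ h'':Z\to Y),$$
with all $c_j\ne0$. Fix one of $h',h''$ with all the displayed entries nonzero. We see that the ties from $X$ to $Z$ and from $Z$ to $Y$ are indexed exactly by $\Sigma$. If $|\Sigma|=3$, we would have two planes in $K^3$ that are orthogonal under a nondegenerate form. So $|\Sigma|=2$, which proves $(*)$.

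(a) The links $l_1,l_2$ belong to distinct objects. By (\ref{L:order})(a), either their upper points or their lower points are comparable. Apply $(*)$ and the uniqueness of ties.

(b) Suppose all three links are sources of arrows. The targets belong to three distinct big objects. Each point of the triple belongs to two links. The two corresponding points of the targets are incomparable, by $(*)$ and the uniqueness of ties. This contradicts (\ref{L:order})(b).

(c) Let $\{(x_i,w_i)\}$ be a tie from $X$ to $W\neq Y$. By (\ref{L:order})(a), some $w_i$ is comparable with $y_i$. If $y_i>w_i$, then $(*)$ gives a two-term tie from $X$ to $Y$, which is impossible. So $w_i>y_i$, and $(*)$ gives the assertion.

The dual statements have the same proofs.
\end{proof}

We can now rephrase (C2). For any two copies, either all or none of the positions of the tie between their originals must join points at the same peak. In the first case we speak of a \emph{tie of the cover}. By (C1), lemma (\ref{L:ties}) also holds for the ties of any cover.

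\section{Simply connected covers}

The \emph{graph} of a cover has the objects and the peaks as vertices. Each point is an edge joining its object to its peak. A representation is \emph{sincere} if every object occurs in it and every peak carries a point. If there is a sincere indecomposable, the graph is connected.

\begin{definition}
A \emph{grading} of a cover is an integer function $\deg$ on its points such that $\deg x-\deg y$ is constant on each tie of the cover. It is \emph{inner} if it has the form $\deg x=a_X+b_g$ for the point $x$ of $X$ at $g$. Equivalently, its alternating sum along every cycle of the graph is zero. The cover is \emph{simply connected} if all its gradings are inner.
\end{definition}

\begin{lemma}\label{L:lift}
Let $N$ be an indecomposable representation of a cover $\U$, with $Z\ne0$. Then $N$ is obtained, by identifying peaks and copies, from a sincere indecomposable representation of a simply connected cover.
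\end{lemma}

\begin{proof}
We may assume that $N$ is sincere, and regard $V$ as a subspace of $MZ$. Suppose a grading has alternating sum $n\ne0$ along some cycle. For $t\in k^*$, let $t^{\deg}$ multiply $M_x$ by $t^{\deg x}$. Conjugation by $t^{\deg}$ preserves the morphisms of $\U$. So $k^*$ acts on the finite set of isomorphism classes having the dimension vector of $N$. The stabilizer of $N$ is infinite, so it contains some $t$ with $t^n\ne1$. Choose an automorphism $u$ of $Z$ such that $\theta=ut^{\deg}$ preserves $V$.

The $k$-linear operator $h\mapsto\theta ht^{-\deg}$ on the morphisms $X\to Z$ preserves the radical and is $K_X$-linear on the quotient. An irreducible polynomial over $k$ has only one root in $\bar k$, so generalized eigenspaces are defined over $k$. Hence the quotient has a $K_X$-basis represented by generalized eigenvectors. These give a decomposition $Z=\bigoplus X_i$ and eigenvalues $\lambda_i\in\bar k^*$. The component of $X_i$ at a point $x$ lies in the generalized eigenspace of $\theta$ for $\lambda_it^{\deg x}$.

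Form a new cover whose objects are the couples $(X,\lambda)$ that occur. If $x$ was at $g$, place the point $x$ of $(X,\lambda)$ at the peak $(g,\lambda t^{\deg x})$. Condition (C1) is inherited, and (C2) holds because $\deg$ is a grading. Since $V$ is the sum of its generalized eigenspaces, $N$ comes from a sincere indecomposable representation of the new cover.

The new graph has more vertices than the old one, for otherwise $t^n=1$. The number of vertices is bounded in terms of $Z$, so repeating the construction ends with a simply connected cover.
\end{proof}

An object of a cover is a \emph{sink} if each of its points is minimal among the points at its peak. Equivalently, no nonzero radical morphism starts at it. We write $\U\setminus X$ for the cover obtained by deleting $X$ and keeping all peaks.

\begin{lemma}\label{L:sink}
A simply connected cover $\U$ with at least one object has a sink. If $X$ is any sink, then $\U\setminus X$ is simply connected.
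\end{lemma}

\begin{proof}
For a link $l=(x,x')$, put $\Delta l=\deg x-\deg x'$. An arrow $l\to l'$ imposes the equation $\Delta l=\Delta l'$, and a three-term tie imposes two such equations.

For each object $X$ we keep some of these equations. If a three-term tie starts at $X$, keep its two equations. Otherwise, for each link of $X$ that is the source of an arrow, keep the equation of the arrow with the highest target. By (\ref{L:ties})(a) and (c), any other equation with source $l$ follows from the kept ones and from an arrow with source lower than $l$. By induction, the kept equations imply all the others.

Let $\mu_X$ be the number of points of $X$ that are minimal at their peaks. These points occur in no tie starting at $X$. So, by (\ref{L:ties})(b), we keep at most $r_X-\mu_X-1$ equations for $X$ when $X$ is not a sink. If there were no sink, the gradings would therefore have rank at least $\sum_X(\mu_X+1)$. This is at least the number of objects plus the number of peaks that carry a point. The inner gradings have smaller rank, a contradiction.

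Now let $X$ be a sink, and consider a grading of $\U\setminus X$. By the dual of (\ref{L:ties}), the equations of the ties ending at $X$ amount to prescribing $\Delta$ on at most $r_X-1$ links of $X$. This can always be done. So the grading extends to $\U$, and is therefore inner.
\end{proof}

It follows that the objects of a simply connected cover can be totally ordered so that all nonzero radical morphisms go strictly downwards. In particular, $\End X=K_X$, each object has at most one point at each peak, and each object is a sink or has a path to a sink.

\begin{proposition}\label{P:directed}
A simply connected cover $\U$ has finitely many indecomposable representations, and none of them lies on a cycle.
\end{proposition}

\begin{proof}
We use induction on the number of objects. Call an indecomposable \emph{good} if it has finitely many predecessors and neither it nor any of them lies on a cycle. Predecessors of good indecomposables are good. If a right almost split map ends at $N$ and all summands of its domain are good, then $N$ is good.

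\smallskip\noindent\emph{Step 1: $\widehat X$ is good for each sink $X$.}
Let $\sigma:Z\to X$ be the minimal right almost split morphism in the category of the cover. Let $E$ be the representation on $Z$ given by the subspaces $\ker M_g\sigma$. Then $E\to\widehat X$ is right almost split. Write $E=\bigoplus E_c$ and $Z=\bigoplus Z_c$ according to the components $c$ of the graph of $\U\setminus X$. Fix $c$ with $E_c\ne0$, and let $P$ be the set of points of $X$ at peaks of $c$.

The set $P$ is connected by the ties ending at $X$. Otherwise the indicator function of one of its connected parts would be a grading that is not inner. So no point of $P$ is maximal at its peak; for $|P|=1$ this follows from $E_c\neq0$. Hence
\begin{equation}\tag{S}\label{E:onto}
M_gZ_c\to M_gX\quad\text{is surjective for every peak $g$ of $c$.}
\end{equation}

Next we show that $E_c$ is a power of one indecomposable $E_1$. By (\ref{E:onto}), $\End E_c$ acts on $\bigoplus_{x\in P}M_x$. The kernel of this action lies in the radical, by minimality of $\sigma$. The image $B$ contains $K_X$, and it suffices to prove that $B$ is simple. If $|P|=1$, then either $B$ is a subfield of $K$, or $B$ acts faithfully and irreducibly. If $|P|>1$, then $B\subseteq K^P$. A morphism from an object of $c$ to $X$ factors through $\sigma$, so it remains a morphism after composition with any $b\in B$. By the uniqueness of the relations, $b$ is constant on each tie. Thus $B=K$.

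By induction and (\ref{L:sink}), $E_1$ is good in $\U\setminus X$. It remains to see that no predecessor of $E_1$ in $\U$ involves $X$. Otherwise there is a nonzero map $N\to N''$, where $N$ is an indecomposable involving $X$, and $N''$ is $E_1$ or a predecessor of it in $\U\setminus X$.

There is a conflation $\widehat X^n\to N\to N'$ with $N'$ a representation of $\U\setminus X$. Since $X$ is a sink, $N\to N''$ factors through $N'$. So some indecomposable summand $N_1$ of $N'$ has a nonzero map to $N''$, and $N_1$ lives on $c$. As $N$ is indecomposable, $\Ext(N_1,\widehat X)\ne0$. By (\ref{E:onto}), this group is a quotient of $\Ext(N_1,E_c)$, so $\Ext(N_1,E_1)\ne0$. We obtain a cycle through $E_1$, $N_1$ and $N''$ in $\U\setminus X$, a contradiction.

\smallskip\noindent\emph{Step 2: all indecomposable projectives are good.}
Every $\widehat Y$ is good, by Step 1 and the remark before the proposition. Let $N=(V,Z,f)$ be indecomposable projective with $V\neq0$. Then every linear map $V\to V'$ extends to a morphism $N\to N'$. So a morphism $N'\to N$ that is nonzero on $V'$ gives a non-nilpotent endomorphism of $N$, and is a split epimorphism. Thus $(0,Z,0)\to N$ is right almost split, and $N$ is good.

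\smallskip\noindent\emph{Step 3: if $N$ is good and $N\to N'$ is irreducible, with $N'$ indecomposable, then $N'$ is good.}
We use induction on the number of predecessors of $N$, and may assume that $N'$ is not projective. Then $\tau N'$ is a predecessor of $N$, with fewer predecessors. By induction, all summands of the middle term of the almost split conflation ending at $N'$ are good. So $N'$ is good.

\smallskip\noindent\emph{Step 4: conclusion.}
If $N$ is good, then $\End N$ is a field and $\Ext(N,N)=0$. This field acts on the multiplicity spaces of $N$, so $q(d)=\dim\End N$ is bounded by a linear function of $d$. By (\ref{L:tits}) and discreteness, there are finitely many good indecomposables.

Suppose some indecomposable $N$ with $Z\ne0$ is not good. It receives a nonzero map from some $\widehat Y$. Among the good indecomposables with a nonzero map to $N$, choose one that has no path to another. Factoring that map through the source map contradicts Step 3. Finally, the indecomposables with $Z=0$ are finite in number, and no path starts at them.
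\end{proof}

\section{Bounds for sincere representations}

Let $N$ be a sincere indecomposable representation of a simply connected cover $\U$, with dimension vector $d$. In this section, \emph{bounded} means bounded by a number depending only on $\V$. By (C1), the degrees of the graph of $\U$ are bounded. We will bound its number of vertices.

Let $(u,u')=q(u+u')-q(u)-q(u')$, let $e_v$ be the unit vector of a vertex $v$, and put $w_v=q(e_v)$. Thus $w_g=1$ and $w_X=\dim K_X$. By (\ref{P:directed}), $w:=q(d)$ is the dimension of the field $\End N$. All these numbers are integral powers of $p$. Counting dimensions of bimodules gives
$$(e_v,e_{v'})\in w_v\Z\cap w_{v'}\Z,\qquad w_vd_v\in w\Z.$$
Call an object \emph{special} if it is a triple or is not split.

\begin{lemma}\label{L:special}
Any two special objects of $\U$ have a common peak.
\end{lemma}

\begin{proof}
Put $\alpha_v=\max(1,w/w_v)e_v$ and $a_v=q(\alpha_v)$. The lattice with basis $\{\alpha_v\}$ contains $d$. For $u$ in this lattice, the divisibilities above give
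$$(u,\alpha_v)\in a_v\Z,\qquad a_v\in w\Z,\qquad q(u)\in w\Z.$$
Call $u$ a \emph{root} if $u\ge0$ and $q(u)=w$. Let $u$ be a root. By (\ref{L:tits}), if $(u,\alpha_v)<0$, then $u+\alpha_v$ is a root. Likewise, if $(u,\alpha_v)>0$ and $u-\alpha_v$ is nonzero and nonnegative, then $u-\alpha_v$ is a root.

Let $T$ consist of a special object $X$ and its peaks. Put $t=\sum_{v\in T}\alpha_v$ and $a=\min_{v\in T}a_v$.

\smallskip\noindent\emph{Claim: $q(t)=a$. If a lattice vector $u$ is not orthogonal to $T$, there is a rational vector $c\le t$, supported on $T$, with $(u,c)-q(c)\ge a/2$.}

\smallskip
If $X$ is a triple, $q$ restricts to $a$ times the form of type $D_4$, so $q(t)=a$. The vectors $\alpha_g$ of the three peaks, together with $t+\alpha_X$, are orthogonal and have $q=a$. Their pairings with $u$, divided by $a$, are integers with even sum, and are not all zero. So two of these vectors $\beta,\beta'$ satisfy $|(u,\beta)|+|(u,\beta')|\ge2a$. Take $c=\frac12(\pm\beta\pm\beta')$ with suitable signs.

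If $X$ is not split, the two basis vectors $\alpha,\beta$ of $T$ can be named so that $q(\alpha)=a$, $q(\beta)=pa$ and $(\alpha,\beta)=-pa$. Again $q(t)=a$. Take $c=\pm\beta/2$ if $(u,\beta)\ne0$, and $c=\pm(\alpha+\beta/2)$ otherwise. In both cases $(u,c)-q(c)\ge pa/4$. The Claim is proved.

\smallskip
Suppose a second special object, with data $T',t',a'$, has no peak in common with $X$. Then $T$ and $T'$ are orthogonal. If $d_g=0$ for a peak $g$, then $(d,\alpha_g)<0$, and we may add $\alpha_g$ to $d$. So there are roots $u\ge t+t'$; choose a minimal one. By minimality, $(u,\alpha_v)\le0$ wherever $u-t-t'$ is positive. Therefore
$$(u,t)+(u,t')\ge(u,u)=2w.$$
Also $u\ne t+t'$, since $a+a'>w$.

If $u$ is orthogonal to neither $T$ nor $T'$, the Claim gives $q(u-c-c')\le w-a/2-a'/2\le0$. If $u$ is orthogonal to $T'$, say, then $(u,t)\ge2w$, so $0<q(u-t)\le a-w$. Hence $a\ge2w$, and $q(u-c)\le w-a/2\le0$. Both conclusions contradict (\ref{L:tits}).
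\end{proof}

\begin{lemma}\label{L:pump}
If $\U$ has no special object, its number of vertices is bounded.
\end{lemma}

\begin{proof}
Now $q$ is an integral unit form. The positive integer $w$ divides all $d_v$, so $w=q(d)\ge w^2$ and $w=1$. Ovsienko's theorem says that a nonnegative integral vector with $q=1$, for a weakly positive unit form, has all coordinates at most $6$; see \cite[1.0]{Ri2}. So $d_v\le6$.

The ties generate an equivalence relation on the doubles. All members of a class have their upper points at one peak and their lower points at one peak. Consider the connected graph with the peaks as vertices and the classes as edges. The indicator function of the upper points of any class is a grading, and is therefore inner. So this graph is a tree.

If $\U$ is large enough, the tree contains a long path. Such a path traverses two classes $C$ and $C'$, in this order and in the same direction, that consist of copies of the same doubles of $\V$ with the same multiplicities in $d$. Let $g$ and $g'$ be the peaks at which the path leaves $C$ and $C'$. Move the points of $C$ at $g$ to $g'$, and the points of $C'$ at $g'$ to $g$.

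Every peak carries the same points of $\V$ as before, so (C1) holds. A tie position joining a moved point to an unmoved point at the same peak would have put the unmoved point in $C$ or $C'$. So no such position exists, (C2) holds, and the ties are unchanged. We have obtained a new cover $\U^*$.

Write $d_x=d_X$ for the points $x$ of $X$. For both covers, the value of the Tits form at $d$ is
$$\sum_Xd_X^2+\sum_g\Big(d_g^2-d_g\sum_{x\text{ at }g}d_x+\sum_{x>y\text{ at }g}d_xd_y\Big)-\sum_{\text{ties from $X$ to $Y$}}d_Xd_Y.$$
So its value for $\U^*$ is also $1$. But the graph of $\U^*$ has two components, one containing $C$ and the other containing $C'$. By (\ref{L:cleave}) and (\ref{L:tits}), each contributes at least $1$, a contradiction.
\end{proof}

\noindent{\bf Proof of Theorem (\ref{T:space}):}
We first bound the size of $\U$ when it has special objects. Let $G$ be the set of their peaks. By (\ref{L:special}), $|G|$ is bounded. Replace $V_g$ by $0$ for all $g\in G$, and decompose the resulting representation. The special objects split off as summands $\widehat X$.

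Let $N_1$ be any other indecomposable summand with nonzero $Z$-component. By (\ref{L:lift}) and (\ref{L:pump}), it involves a bounded number of objects, and these span a connected subgraph with their peaks. One of them has a point at a peak of $G$, since otherwise $N_1$ would be a proper summand of $N$. Hence every vertex of $\U$ is at bounded distance from $G$, and the size of $\U$ is bounded.

Up to isomorphism, there are finitely many covers of bounded size. By (\ref{P:directed}), each simply connected one has finitely many indecomposables. By (\ref{L:lift}), their push-forwards include all indecomposables of $\V$ with $Z\ne0$. \hfill$\square$

\section{Reduction to space problems}\label{S:reduction}

In this section $k_0=k$, and $\Lambda$ is basic and discrete, with radical $J\ne0$. Let $I\subseteq J$ be a minimal nonzero ideal and put $A=\Lambda/I$. Then $JI=IJ=0$, and $I=e''Ie'$ for primitive idempotents $e',e''$. Let $F',F''$ be the corresponding factors of $\Lambda/J$, so that $I$ is a simple $F''$-$F'$-bimodule.

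Let $\mathcal B$ be the category of triples $T=(T',T'',\rho_T)$, where $T'$ is an $F'$-space, $T''$ is an $F''$-space, and $\rho_T:I\otimes_{F'}T'\to T''$ is linear. Each module $M$ gives a triple
$$\rho(M)=(e'(M/JM),\ IM,\ \text{multiplication}).$$
Every triple with $\rho_T$ surjective arises in this way, from a quotient of some $(\Lambda e')^n$ by a subspace of $I^n$. So $\mathcal B$ is the category of representations of a discrete space problem over $F'$ with one object and one point.

By (\ref{P:directed}), the indecomposables of $\mathcal B$ other than $(0,F'',0)$ are finite in number and have fields as endomorphism rings. They can be numbered $T_1,\dots,T_m$, with $T_m=(F',0,0)$, so that
$$\Hom(T_j,T_i)=0=\Ext(T_i,T_j)\qquad\text{for }i<j.$$
Let $\C_i$ be the category of modules $M$ such that $\rho(M)$ is a sum of copies of $T_i,\dots,T_m$. Then $\C_1$ consists of all $\Lambda$-modules, and $\C_m$ of the $A$-modules.

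\begin{proposition}\label{P:step}
If $\C_{i+1}$ has finitely many indecomposables, then so does $\C_i$.
\end{proposition}

\begin{proof}
Put $T=T_i$ and $K=\End T$. Regard $T'$ and $T''$ as semisimple $\Lambda$-modules on which $K$ acts. For an extension $\xi:0\to Z\to M\to T'\to0$, multiplication by $I$ induces a map $\mu_\xi:I\otimes T'\to Z/IZ$. Let $E(Z)\subseteq\Ext^1_\Lambda(T',Z)$ consist of the classes for which $\mu_\xi$ factors through $\rho_T$. This defines a functor $E$ from $\C_{i+1}$ to $K$-spaces.

A representation $(V,Z,f)$ of $(\C_{i+1},E)$ gives an extension
$$0\to Z\to M\to T'\otimes_KV\to0$$
and a map $\nu_f:T''\otimes_KV\to Z/IZ$. Call it \emph{admissible} if $\nu_f$ is injective.

\smallskip\noindent\emph{Claim 1: taking middle terms gives a bijection, compatible with direct sums, from the isomorphism classes of admissible representations to those of $\C_i$.}

\smallskip
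For any submodule $Z\subseteq M$, the kernel of $\rho(Z)\to\rho(M)$ is a power of the injective object $T_m$. So $\rho(Z)$ is the direct sum of its image and that power.

Let $M\in\C_i$. The sum $B$ of the summands $T_j$ of $\rho(M)$ with $j>i$ is canonical, and $\rho(M)/B\cong T\otimes_KV$ for some $V$. Let $Z$ be the kernel of $M\to T'\otimes_KV$. Then $\rho(Z)$ has image $B$, so $Z\in\C_{i+1}$. Also $IM/IZ=T''\otimes_KV$, so the extension is given by an admissible representation. This representation is determined by $M$ up to isomorphism.

Conversely, start with an admissible representation. The image $B$ of $\rho(Z)\to\rho(M)$ is a sum of $T_j$ with $j>i$. The cokernel is $T\otimes_KV$, because $\nu_f$ is injective. Since $\Ext(T_i,T_j)=0$ for $j>i$, we have $\rho(M)\cong B\oplus(T\otimes_KV)$. Thus $M\in\C_i$, and the previous construction recovers $Z$, $V$ and $f$.

\smallskip
Let $Q$ be an injective cogenerator of the $A$-modules, and let $E'\subseteq E$ be the subfunctor generated by $E(Q)$. The correspondence with $E$-spaces in (\ref{R:spaces}) applies without change to the $R$-category $\C_{i+1}$.

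\smallskip\noindent\emph{Claim 2: a representation is admissible if and only if its $E$-space $(V,L)$ satisfies $L\supseteq\Hom_K(V,E'-)$.}

\smallskip
Let $P\to T'$ be a projective cover. Then $JP$ is an $A$-module, $IP=I\otimes T'$, and $\Ext^1_\Lambda(T',Q)$ is the cokernel of $\Hom(P,Q)\to\Hom(JP,Q)$. Since $Q$ is injective over $A$, restriction to $IP$ identifies this cokernel with $\Hom(I\otimes T',Q)$. Therefore
$$\Hom_K(V,E(Q))=\Hom_\Lambda(T''\otimes_KV,Q),$$
and $L(Q)$ is the image of $\Hom(\nu_f,Q)$. So $\nu_f$ is injective exactly when $L(Q)=\Hom_K(V,E(Q))$. This space generates the subfunctor $\Hom_K(V,E'-)$, which proves the Claim.

\smallskip
By the two claims, the modules of $\C_i$ without summands in $\C_{i+1}$ correspond bijectively to the $(E/E')$-spaces, compatibly with direct sums. For fixed $V$, the object $Z$, and hence $M$, has bounded length. Since $\Lambda$ is discrete, so is the problem given by $E/E'$. The maximal ideal of $R$ annihilates $E$, so the image of $\C_{i+1}$ under $E/E'$ is a $k$-category. Now (\ref{T:space}) applies.
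\end{proof}

\noindent{\bf Proof of Theorem (\ref{T:closed}):}
We may assume that $\Lambda$ is basic and not semisimple. By induction on length, the discrete algebra $A$ has finite type. Apply (\ref{P:step}) for $i=m-1,\dots,1$. \hfill$\square$

\section{The property EBTII}

Now $k_0$ is arbitrary, and $k$ is its separable closure. Let $\widetilde R$ be the strict henselization of $R$. It is an artinian local ring with residue field $k$, and is a union of finite \'etale local $R$-algebras $R'$. Write $\widetilde M=M\otimes_R\widetilde R$. This operation preserves length and commutes with $\Hom$ and $\Ext$. Since $k/k_0$ is separable, it also commutes with the radical of the module category. In particular, $\widetilde\Lambda$ is representation-infinite if $\Lambda$ is.

Every $\widetilde\Lambda$-module has the form $M\otimes_{R'}\widetilde R$ for some $R'$ and some $\Lambda\otimes_RR'$-module $M$. As $R'$ is separable over $R$, it is then a summand of $\widetilde M$.

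Let $M$ be indecomposable and put $D_M=\End M/\rad\End M$. Then $D_M\otimes_{k_0}k$ is a product of $t$ matrix algebras $M_s(K_j)$, permuted transitively by the Galois group. So $\widetilde M$ is a sum of $ts$ indecomposables of a common length $\lambda(M)$. Let $\sigma(M)=s[K_1:k]$, the $k$-dimension of a simple $D_M\otimes k$-module. Since $\el(M)=\ell(M)/\dim_{k_0}D_M$, we have
$$\lambda(M)=\el(M)\,\sigma(M).$$

\begin{lemma}\label{L:family}
If $\Lambda$ is representation-infinite, there are infinitely many non-isomorphic indecomposables $M_i$ with $\lambda(M_i)$ bounded. If $k_0$ is infinite, they can be chosen with $\ell(M_i)$ bounded.
\end{lemma}

\begin{proof}
By (\ref{T:closed}), $\widetilde\Lambda$ is not discrete, which gives the first assertion.

Let $k_0$ be infinite. Consider the least length in which $\widetilde\Lambda$ has infinitely many modules. Infinitely many of them are middle terms $N_\xi$ of extensions $\xi\in W=\Ext^1(S,Z)$, for a fixed simple module $S$ and a fixed module $Z$. Here $W$ is a finite-dimensional $k$-space, with its Zariski topology.

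Each isomorphism class is a constructible subset of $W$. Indeed, the length of $\Hom(C,N_\xi)$ is determined by the rank of the map $\Hom(C,S)\to\Ext^1(C,Z)$, which depends linearly on $\xi$. The multiplicity of a given indecomposable in $N_\xi$ is determined by three such lengths, coming from its source map.

Let $Y\subseteq W$ be a minimal closed subset meeting infinitely many classes. It is irreducible. No class is dense in it, since such a class would contain a nonempty open subset. The variety $Y$ has dense rational points, so it is geometrically reduced. Hence a dense open subset of $Y$ is \'etale over an affine space.

All these data, including $S$ and $Z$, are defined over some $R'$ with residue field $k'$. Since $k'$ is infinite, the points of $Y$ above $k'$-rational points are dense, so they meet infinitely many classes. They are defined over separable extensions of $k'$ of bounded degree. The corresponding $N_\xi$ are therefore summands of modules $\widetilde M$ with $\ell(M)$ bounded. These modules $M$ must have infinitely many non-isomorphic indecomposable summands.
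\end{proof}

We use standard facts on Auslander--Reiten quivers, see \cite{ARS}. For an arrow $M'\to M$, let $a$ and $b$ be the dimensions of $\Irr(M',M)$ over $D_{M'}$ and over $D_M$. Tensoring this bimodule with simple modules shows that
$$\sigma(M')\le b\,\sigma(M),\qquad\sigma(M)\le a\,\sigma(M').$$
For non-projective $M$ we have $D_{\tau M}\cong D_M$. Dividing the length relation of the almost split sequence by $\dim_{k_0}D_M$ gives
\begin{equation}\tag{A}\label{E:add}
\el(M)+\el(\tau M)=\sum_{M'\to M}b\,\el(M').
\end{equation}
The functors $\tau^{\pm1}$ multiply length by at most a constant. So length and endolength grow by at most a constant factor along the arrows of the quiver, in either direction.

\begin{lemma}\label{L:climb}
Let $M_1,M_2,\dots$ be non-isomorphic indecomposables with $\lambda(M_i)\le n$. For every $d$ there is an $r$ such that infinitely many indecomposables of endolength greater than $d$ lie at distance at most $r$ from some $M_i$ in the Auslander--Reiten quiver.
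\end{lemma}

\begin{proof}
Suppose this fails for $d$. The quiver is locally finite. So for each $r$ and almost all $i$, the ball of radius $r$ around $M_i$ consists of non-projective, non-injective modules of endolength at most $d$.

By (\ref{E:add}), the degrees and valuations inside these balls are at most $4d$ and $2d$, and $\sigma$ changes by a factor of at most $2d$ along an arrow. Thus for each $r$ the balls, together with the functions $\el$ and $\sigma$, have finitely many isomorphism types. Along a subsequence they converge to a connected stable valued translation quiver $\Delta$ with a base point. On $\Delta$ we have $1\le\el\le d$, and (\ref{E:add}) holds. The function $\sigma$ is $\tau$-invariant and is constant along the arrows with $a=b=1$.

Average $\el$ over each $\tau$-orbit with an invariant mean on $\Z$. We obtain a positive $\tau$-invariant function $\bar e$ with $2\bar e(M)=\sum b\,\bar e(M')$. Join the orbit of the base point to any other orbit by a shortest chain of adjacent orbits, choosing one arrow for each step. The generalized Cartan matrix $C$ of this valued path satisfies $C\bar e\ge0$. By Vinberg's theorem \cite[Chapter 4]{Kac}, $C$ is of finite or affine type. So the path has at most two edges with nontrivial valuation.

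It follows that $\sigma\le4d^2n$ on $\Delta$, and hence $\lambda\le L:=4d^3n$. So there is an $M_i$ whose ball of radius $2^L$ contains no injective module and satisfies $\lambda\le L$.

Factor the inclusion of $M_i$ in its injective envelope through source maps, $2^L$ times. This gives a chain of $2^L$ irreducible maps inside the ball with nonzero composite. After tensoring with $\widetilde R$, these are radical maps between sums of indecomposables of length at most $L$, and their composite is still nonzero. But by the Harada--Sai lemma, any composite of $2^L-1$ non-isomorphisms between indecomposables of length at most $L$ vanishes.
\end{proof}

\noindent{\bf Proof of Theorem (\ref{T:main}):}
Take the modules $M_i$ of (\ref{L:family}), and fix $d$. The infinitely many indecomposables given by (\ref{L:climb}) lie at bounded distance from the $M_i$. So their endolengths are bounded, and infinitely many of them have one and the same endolength, greater than $d$. As $d$ is arbitrary, $\Lambda$ satisfies EBTII.

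If $k_0$ is infinite, their lengths are bounded as well, so infinitely many of them also have the same length. This length is greater than $d$, because $\ell\ge\el$. \hfill$\square$

\begin{thebibliography}{CCWX}

\bibitem[ARS]{ARS} M. Auslander, I. Reiten, S. O. Smal\o, \emph{Representation Theory of Artin Algebras}, Cambridge University Press, 1995.

\bibitem[Ba]{Ba} R. Bautista, On algebras of strongly unbounded representation type, Comment. Math. Helv. 60 (1985).

\bibitem[BGRS]{BGRS} R. Bautista, P. Gabriel, A. V. Roiter, L. Salmer\'on, Representation-finite algebras and multiplicative bases, Invent. Math. 81 (1985).

\bibitem[BLS]{BLS} R. Bautista, F. Larri\'on, L. Salmer\'on, On simply connected algebras, J. London Math. Soc. 27 (1983).

\bibitem[BPS]{BPS} R. Bautista, E. P\'erez, L. Salmer\'on, A representation embedding for algebras of infinite type, arXiv:2406.03370.

\bibitem[Bo1]{Bo1} K. Bongartz, Indecomposables are standard, Comment. Math. Helv. 60 (1985).

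\bibitem[Bo2]{Bo2} K. Bongartz, Representation embeddings and the second Brauer--Thrall conjecture, arXiv:1611.02017.

\bibitem[CCWX]{CCWX} L. Chen, Z. Chen, Y. Wen, W. Xia, Composition factors and finite representation type, arXiv:2610.38813.

\bibitem[CB]{CB} W. Crawley-Boevey, Modules of finite length over their endomorphism rings, London Math. Soc. Lecture Note Ser. 168, 1992.

\bibitem[DP]{DP} P. Dr\"axler, J. A. de la Pe\~na, On the existence of postprojective components in the Auslander--Reiten quiver of an algebra, Tsukuba J. Math. 20 (1996).

\bibitem[DRSS]{DRSS} P. Dr\"axler, I. Reiten, S. O. Smal\o, \O. Solberg, Exact categories and vector space categories, Trans. Amer. Math. Soc. 351 (1999), 647--682.

\bibitem[En]{En} H. Enomoto, Representation embeddings and the third Brauer--Thrall conjecture, arXiv:2611.06325.

\bibitem[Ga]{Ga} P. Gabriel, The universal cover of a representation-finite algebra, Lecture Notes in Math. 903, 1981.

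\bibitem[GG]{GG} R. Gordon, E. L. Green, Representation theory of graded Artin algebras, J. Algebra 76 (1982).

\bibitem[HPR]{HPR} D. Happel, U. Preiser, C. M. Ringel, Vinberg's characterization of Dynkin diagrams using subadditive functions with application to DTr-periodic modules, Lecture Notes in Math. 832, 1980.

\bibitem[Kac]{Kac} V. G. Kac, \emph{Infinite Dimensional Lie Algebras}, third edition, Cambridge University Press, 1990.

\bibitem[NR1]{NR} L. A. Nazarova, A. V. Roiter, Kategorielle Matrizen-Probleme und die Brauer--Thrall-Vermutung, Mitt. Math. Sem. Giessen 115 (1975).

\bibitem[NR2]{NR2} L. A. Nazarova, A. V. Roiter, The norm of a relation, separating functions and representations of marked quivers, arXiv:math/0206052.

\bibitem[PS]{PS} J. A. de la Pe\~na, D. Simson, Prinjective modules, reflection functors, quadratic forms, and Auslander--Reiten sequences, Trans. Amer. Math. Soc. 329 (1992), 733--753.

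\bibitem[Ri1]{Ri1} C. M. Ringel, Report on the Brauer--Thrall conjectures, Lecture Notes in Math. 831, 1980.

\bibitem[Ri2]{Ri2} C. M. Ringel, \emph{Tame Algebras and Integral Quadratic Forms}, Lecture Notes in Math. 1099, 1984.

\bibitem[RS]{RS} A. V. Roiter, V. V. Sergeichuk, Existence of a multiplicative basis for a finitely spaced module over an aggregate, arXiv:0709.2455.

\bibitem[Sch]{Sch} K. Schlegel, with an appendix by A. Fernandez Herrero, Constructible subcategories and unbounded representation type, arXiv:2507.22192.

\bibitem[Sm]{Sm} S. O. Smal\o, The inductive step of the second Brauer--Thrall conjecture, Canad. J. Math. 32 (1980).

\end{thebibliography}

\end{document}
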